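\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\begin{document}
\begin{center}\Large
Spurious eigenvalues of complex Jacobi matrix sequences:\\
a meromorphic counterexample to the\\ Baker--Gammel--Wills conjecture
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
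\end{center}

\begin{abstract}
We construct a function, meromorphic in the whole plane and analytic at the origin, whose diagonal Pad\'e approximants of all large orders have poles tending to the origin. No subsequence of them converges uniformly in any neighborhood of the origin. Thus the Baker--Gammel--Wills conjecture fails for functions meromorphic in the plane, and it fails even in its local form, which answers a question of Lubinsky. In matrix terms, there is a complex Jacobi matrix whose Weyl function is meromorphic off the origin, while the spectral radii of its principal blocks tend to infinity. The proof uses the Toda flow in imaginary time to separate the local spectrum of a Jacobi matrix from the singularities of its Weyl function.
\end{abstract}
\noindent{\bf AMS Classification (2020): 41A21, 47B36, 15A18, 37K10}

\section{Introduction and preliminary discussion}

Take complex numbers $B_k$ and $A_k\ne0$, and let
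\[
J_n=\left[\begin{array}{cccc}
B_0&1&&\\ A_1&B_1&\ddots&\\ &\ddots&\ddots&1\\ &&A_{n-1}&B_{n-1}
\end{array}\right]
\]
be the principal blocks of an infinite Jacobi matrix $J_\infty$. The polynomials $Q_n(Z)=\det(Z-J_n)$ solve
\begin{equation}\label{rec}
y_{k+1}=(Z-B_k)y_k-A_ky_{k-1}.
\end{equation}
The series $F(Z)=\sum_{j\ge0}(J_\infty^j)_{00}Z^{-j-1}$, when it converges near infinity, is the {\em Weyl function}. The eigenvalues of $J_n$ are the poles of its $n$th Pad\'e approximant $P_n/Q_n$.

Golinskii and Serra-Capizzano \cite{GS} proved that, under trace-norm conditions, all but a few eigenvalues of such non-Hermitian matrices cluster at the expected set. They also pointed out the meaning of this for Pad\'e approximants. Uniform convergence of the approximants is decided by the few remaining eigenvalues (see \cite{Be}). The question we study is whether these can be avoided by passing to a subsequence.

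\begin{definition}
Let $\varphi$ be holomorphic at infinity. Its {\em $n$th Pad\'e approximant} is $p/q$, where $p,q$ are coprime polynomials, $\deg q\le n$ and $q\varphi-p=O(z^{-n-1})$. If $f(\zeta)=\varphi(1/\zeta)$, then $(p/q)(1/\zeta)$ is the diagonal approximant $[n/n]$ of $f$ at the origin.
\end{definition}

\begin{definition}
For a Weyl function $F$ put $R_k=Q_kF-P_k$. The {\em Weyl pair} of $F$ at the index $k$ is $M_-=Q_{k-1}/Q_k$, $M_+=R_k/R_{k-1}$.
\end{definition}

If $f$ is meromorphic in the plane, $[n/n]\to f$ in capacity by the Nuttall--Pommerenke theorem \cite{Nu,Po}. The full sequence may nevertheless be unbounded at every point $\zeta\ne0$ \cite{Wa}. In 1961 Baker, Gammel and Wills \cite{BGW} conjectured that, for $f$ meromorphic in the unit disk, some subsequence converges locally uniformly there, away from the poles of $f$. Lubinsky \cite{L03} disproved this with a Rogers--Ramanujan fraction, which has a natural boundary. Buslaev \cite{Bu} gave an algebraic counterexample, holomorphic in the disk.

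These examples leave two forms of the conjecture untouched. One concerns functions meromorphic in the whole plane; see \cite{L85} for a class of entire functions where it holds, and \cite{St,L14,L18} for discussion. The other asks only for uniform convergence in {\em some} neighborhood of the origin. Lubinsky's fraction converges for $|\zeta|<1/4$, and in \cite[Section 1]{L03} he raised the problem of finding an example with no such neighborhood. We disprove both forms with one function (Theorem \ref{main}):
\begin{quote}\em
There is a function meromorphic in $\C$ and analytic at $0$ such that, for every large $n$, $[n/n]$ has a pole $\zeta_n$, and $\zeta_n\to0$.
\end{quote}
The case of entire functions is not settled here.

We build Jacobi matrices which, near every index, resemble one with two short spectral bands, at least one of them far from the origin. Their Weyl functions are nevertheless singular only near the origin. The bands are carried outwards by many small oscillations on separated scales, none of which changes the true spectrum. Oscillations with this property go back to Gasymov \cite{Ga}. We obtain ours as stable solutions of the Toda equations \cite{Fl} in imaginary time. Moving outwards through oscillations tangent to the level sets of a convex function is an idea from the theory of proper holomorphic disks and bounded minimal surfaces \cite{FG,Na}. The Riemann--Hilbert description of orthogonal polynomials is that of \cite{FIK}.

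Section \ref{s2} shows that a distant band forces a distant pole. Section \ref{s3} treats deformations of one band. In Section \ref{s4} we couple two bands and prove the inductive step. The main results are in Section \ref{s5}, and Section \ref{s6} contains remarks. A two-scale limit is proved in the Appendix.

\section{Branching and attracting}\label{s2}

\begin{definition}
A function holomorphic near infinity is {\em branched beyond $r$} if there is no closed discrete set $E\subset\C$ such that it has a single-valued meromorphic continuation to $\{|Z|>r\}\setminus E$.
\end{definition}

For a Weyl function $F$ and $T\in[1,2]$, let $\varphi_T(z)$ be the sum of the negative powers in the Laurent expansion of $e^{Tz}F(z^3)$ near infinity. The difference $\varphi_T(z)-e^{Tz}F(z^3)$ is entire.

\begin{theorem}\label{montel}
Let $M^*_\pm$ be holomorphic, with $|M^*_\pm|<1/2$, for $r'\le|Z|\le\infty$. Assume that both are branched beyond $r$. Then there is $\delta>0$ with the following property. Suppose that the Weyl pair of some $F$ at some index $k$ is within $\delta$ of $(M^*_-,M^*_+)$ on $|Z|\ge r'$. Then, for $T\in[1,2]$ and $3k\le n\le3k+5$, the $n$th approximant of $\varphi_T$ has a pole in $|z|^3>r$.
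\end{theorem}
\begin{proof}
Otherwise there is a sequence of data $(F,k,n,T)$ whose Weyl pairs tend to $M^*_\pm$ and whose denominators $q$ have no zeros in $\Omega=\{|z|^3>r\}$. We may assume that $T$ converges. Below, $Q,P,R,M_\pm$ are evaluated at $z^3$.

Since $Q_kP_{k-1}-Q_{k-1}P_k$ is a nonzero constant, there are entire functions $U,V$ with
\begin{equation}\label{UV}
e^{Tz}q=UQ_k+VQ_{k-1},\qquad q\varphi_T-p=UR_k+VR_{k-1}.
\end{equation}
Division by $Q_k$ and by $R_{k-1}$ gives
\begin{equation}\label{UV2}
U+VM_-=e^{Tz}\hat q,\qquad UM_++V=\hat r,
\end{equation}
where $\hat q,\hat r$ are holomorphic for $|z|^3>r'$ and are $O(z^5)$ at infinity. Normalize so that $\max(|U|+|V|)=1$ on $|z|^3=2r'$. By the maximum principle $z^{-5}\hat q$ and $z^{-5}\hat r$ are uniformly bounded outside this circle. Solving (\ref{UV2}) for $U,V$ shows that these are locally uniformly bounded in $\C$. Along a subsequence we obtain a limit $(U^*,V^*)\not\equiv0$ satisfying (\ref{UV2}) with $M^*_\pm$ and with $\hat q^*,\hat r^*$ meromorphic at infinity. Neither $\hat q^*$ nor $\hat r^*$ vanishes identically, since otherwise $M^*_-$ or $M^*_+$ would be a quotient of entire functions.

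Let $o=e^{2\pi i/3}$. Suppose that $(U^*,V^*)(oz)$ and $(U^*,V^*)(z)$ were proportional for all $z$. Then (\ref{UV2}) would give
\[
e^{T(o-1)z}\hat q^*(oz)\hat r^*(z)=\hat q^*(z)\hat r^*(oz),
\]
which is impossible at infinity. Hence the three points $[V^*:-U^*](o^jz)$, $j=0,1,2$, of the projective line are defined and distinct off a closed discrete set $E$.

By (\ref{UV}), the map $z\mapsto[Q_k:Q_{k-1}](z^3)$ omits the three points $[V:-U](o^jz)$ in $\Omega$. Sending these to $0,1,\infty$ and applying Montel's theorem, we see that our maps form a normal family in $\Omega\setminus E$. A limit of them continues $M^*_-$ meromorphically, a contradiction.
\end{proof}

\section{Isospectral deformations of one band}\label{s3}

Let $\cB$ be a commutative unital Banach algebra with an isometric automorphism. We write the latter as a shift $f_n\mapsto f_{n+1}$ and put $\nabla f_n=f_{n+1}-f_n$. The basic example is the algebra $W_N$ of $N$-periodic sequences $f_n=\sum\hat f(\xi)e^{i\xi n}$, $-\pi<\xi\le\pi$, with the norm $\sum|\hat f(\xi)|$. The mean over $n$ is $\langle f\rangle=\hat f(0)$. The Wiener algebras $W(\T)$ and $W(\mathbb Z_P\times\T)$ are defined in the same way.

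Fix a large absolute constant $\rho$. Let $\cA=\cA(\cB)$ consist of the Laurent series $f=\sum f^{(i)}x^i$ with $\|f\|=\sum\|f^{(i)}\|\rho^i<\infty$. Subscripts such as $\ge0$ or $<0$ select the corresponding powers of $x$. ``Small'' means smaller than an absolute constant, {\em independent of $\cB$ and in particular of $N$}. Everything below also holds for the radius $2\rho$, and by uniqueness the objects obtained for the two radii agree where both are defined.

A {\em band} is a pair $b\in\cB$, $\alpha\in\cA_{\ge0}$ with $b$ and $\alpha-1$ small. It stands for the recurrence
\[
y_{n+1}=x_ny_n-\alpha_n(x)y_{n-1},\qquad x_n=x-b_n .
\]
The equations
\begin{equation}\label{ric}
m^-_{n+1}=(x_n-\alpha_nm_n^-)^{-1},\qquad m_n^+=\alpha_n(x_n-m^+_{n+1})^{-1}
\end{equation}
are contractions on the ball of radius $2/\rho$ in $\cA$. Their solutions are the ratios $m^-_n=y_{n-1}/y_n$ and $m^+_n=\tilde y_n/\tilde y_{n-1}$ of the growing and the decaying solution. We have
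\begin{equation}\label{step}
\begin{pmatrix}x_n&-\alpha_n\\1&0\end{pmatrix}\Psi_n=\Psi_{n+1}\diag\Big(\frac1{m^-_{n+1}},m^+_n\Big),
\qquad \Psi_n=\begin{pmatrix}1&m_n^+\\m_n^-&1\end{pmatrix}.
\end{equation}
The {\em multiplier} is $1/(m^-_{n+1}m_n^+)=x^2e^{\ell_n}$, where
\[
\ell_n=-\log\alpha_n+\log\Big(1-\frac{b_n+\alpha_nm^-_n}x\Big)+\log\Big(1-\frac{b_n+m^+_{n+1}}x\Big).
\]
Put $u=(u^1,u^2)=(\ell^{(0)},\ell^{(-1)})$ and $\phi=\ell_{\ge1}$.

\begin{lemma}\label{coord}
The pair $(u,\phi)$ is a system of analytic coordinates on bands near $(b,\alpha)=(0,1)$, with bounds independent of $\cB$. If $\phi=0$, then $\alpha$ does not depend on $x$ and $u=(-\log\alpha,-2b)$.
\end{lemma}
\begin{proof}
By (\ref{ric}), the variations of $m^\pm$ at $(0,1)$ are $O(\rho^{-1}\|\delta\alpha\|+\rho^{-2}\|\delta b\|)$. So $\delta\ell=-\delta\alpha-2\delta b/x$, with a relative error $O(\rho^{-2})$, and the inverse function theorem applies. If $\alpha$ does not depend on $x$, then $m^\pm$ contain only negative powers. This gives the last assertion.
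\end{proof}

We now let a band depend on a time $s$. Given $\eta\in\cA_{\ge0}$, define $\dot b\in\cB$ and $\gamma\in\cA_{\ge0}$ by division with remainder in the first of the equations
\begin{equation}\label{toda}
\begin{aligned}
\eta_{n+1}\alpha_{n+1}-\eta_{n-1}\alpha_n&=x_n\gamma_n+\dot b_n,\\
\dot\alpha_n&=\alpha_n(\gamma_n+\gamma_{n-1}-\eta_nx_n+\eta_{n-1}x_{n-1}).
\end{aligned}
\end{equation}
Put
\[
\kappa_n=\gamma_{n-1}+\eta_{n-1}(x_{n-1}-m_n^+)-\eta_n\alpha_nm_n^- .
\]
The map $\eta\mapsto\kappa_{\ge1}$ is a small perturbation of $\eta_n\mapsto x\eta_{n-1}$. So each $h\in\cA_{\ge1}$ determines a unique $\eta$ with $\kappa_{\ge1}=h$. We call $h$ the {\em speed} and write $\cF(u,\phi,h)=(\kappa^{(0)},\kappa^{(-1)})$. This function is analytic, and linear in $h$.

\begin{lemma}\label{gauge}
For $\cB=W_N$, along the flow $(\ref{toda})$ we have $\dot\ell=\nabla\kappa$. In the coordinates above the flow is therefore
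\begin{equation}\label{cons}
\dot\phi=\nabla h,\qquad \dot u=\nabla\cF(u,\phi,h),
\end{equation}
and $\langle\ell\rangle$ is conserved. Moreover,
\begin{equation}\label{equiv}
\Psi_n(s)\diag\Big(\exp\int_0^s\kappa_n\,ds',\,1\Big)=e^{f_n}H_n\Psi_n(0),
\end{equation}
where $f_n$ is scalar and the matrix $H_n$ is holomorphic and invertible in $|x|\le\rho$.
\end{lemma}
\begin{proof}
Choose $\beta_n$ with $\nabla\beta=\gamma$. Differentiating the recurrence and comparing the coefficients of $y_n$ and $y_{n-1}$, one finds that (\ref{toda}) says exactly that
\[
\dot y_n=\beta_ny_n-\eta_n\alpha_ny_{n-1}
\]
carries solutions to solutions. For the vector $(y_n,y_{n-1})$ this is a linear equation with coefficients holomorphic in the disk, and $H_n$ is its fundamental matrix. The transported ratios are periodic solutions of (\ref{ric}), so by uniqueness and continuity they remain equal to $m^\pm$. The logarithmic derivative of $y_n/\tilde y_{n-1}$ is then $\kappa_n$. This gives (\ref{equiv}). The multiplier is the quotient of two consecutive values of $y_n/\tilde y_{n-1}$, so $\dot\ell=\nabla\kappa$.
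\end{proof}

For $\phi=0$ and $h=ix$ we have $\eta=i$ and $\cF_n=-i(b_{n-1},2\alpha_n)$. This is the Toda lattice in imaginary time. On the mode $\xi$, its linearization at $u=0$ is
\[
E(\xi)=\begin{pmatrix}0&\frac i2(1-e^{-i\xi})\\2i(e^{i\xi}-1)&0\end{pmatrix}.
\]
The eigenvalues are $\pm\omega$, where $\omega=2|\sin(\xi/2)|$, and the eigenvectors are $(1,\mp2\sgn(\xi)e^{i\xi/2})$.

Let $\cB_N$ be the Banach algebra of functions $f_n(s)$, $s\ge0$, that are $N$-periodic in $n$ and continuous in $s$, and tend to a constant independent of $n$ as $s\to\infty$. Its norm is $\sum_\xi\sup_s|\hat f(\xi,s)|$. Fix a smooth compactly supported function $\psi$ on $[0,\infty)$ which equals $1$ near $0$. Given $g\in\cA_{\ge0}(W_N)$, put
\begin{equation}\label{prof}
\hat\phi(\xi,s)=\psi(\omega s)\hat g_{\ge1}(\xi),\qquad
\hat h(\xi,s)=\frac{\omega\psi'(\omega s)}{e^{i\xi}-1}\,\hat g_{\ge1}(\xi)\quad(\xi\ne0),\qquad\langle h\rangle=ix .
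\end{equation}
Then $\dot\phi=\nabla h$, and for large $s$ we have $\phi=\langle g_{\ge1}\rangle$ and $h=ix$.

\begin{proposition}\label{bvp}
For small $g$ and small $\mu\in\C$, the system $(\ref{cons})$, $(\ref{prof})$ has a unique small solution $u\in\cB_N^2$ with $u^1(0)=g^{(0)}$ and $\langle u^2\rangle=\mu$. It is analytic in $(g,\mu)$, with bounds independent of $N$.
\end{proposition}
\begin{proof}
Let $\mathcal N$ be $\cF$ minus the terms of order $0$ and $1$ in the expansion of $\cF(u,0,ix)$ at $u=0$. The equation is
\[
\partial_s\hat u=E(\xi)\hat u+(e^{i\xi}-1)\hat{\mathcal N}.
\]
The zero mode is the constant $(\langle g^{(0)}\rangle,\mu)$. For $\xi\ne0$, integrate the stable component forward and the unstable one backward. The unique bounded solution with the given $u^1(0)$ is
\begin{equation}\label{fix}
\hat u=\mathcal P(\xi)\hat g^{(0)}+\mathcal K(\xi)\hat{\mathcal N},
\end{equation}
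where $\mathcal P=O(e^{-\omega s})$ and the integral operator $\mathcal K$ has a kernel $O(\omega e^{-\omega|s-s'|})$. The constants are absolute, because $|e^{i\xi}-1|=\omega$ and the eigenvectors of $E$ are uniformly transversal. Thus $\mathcal K$ is bounded on $\cB_N$, uniformly in $N$. Both $\mathcal N$ and $\partial_u\mathcal N$ vanish at $(0,0,ix)$, so (\ref{fix}) is a contraction.
\end{proof}

At $s=0$ this solution has $\ell_{\ge0}=g$. We denote its part $\ell_{<0}$ by $\cD(g,\mu)$. As $s\to\infty$ the band tends to a constant one. Conservation of $\langle\ell\rangle$ therefore gives
\begin{equation}\label{mean}
\langle\cD(g,\mu)\rangle=\cD(\langle g\rangle,\mu).
\end{equation}

\begin{lemma}\label{tilt}
Fix $N$ and a small $\phi$ independent of $n$. Suppose that a solution with $h=ix$ stays close enough to its constant limit. Then the solution with the same initial value and $h=i\varrho x$, $|\varrho-1|\le1/10$, also stays close to this limit and converges to it. The estimates are uniform on compact sets of constant bands.
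\end{lemma}
\begin{proof}
For fixed $\langle u\rangle$, (\ref{cons}) is a holomorphic vector field in finitely many variables. Its eigenvalues at the equilibrium are within $\omega/10$ of the numbers $\pm\omega$, $\xi\neq0$. The local stable manifold is a complex manifold, so the field multiplied by $\varrho$ is tangent to it as well. On this manifold the eigenvalues of the new field still have negative real parts.
\end{proof}

The last result of this section describes data with a fast period $P$ and a slow period $N$. We put $t_n=2\pi n/N$, where $N$ runs through the multiples of $P$. The proof is in the Appendix.

\begin{proposition}\label{two}
There is an analytic map $\mathcal T$, commuting with translations, from a small ball in $\cA_{\ge0}(W(\T))$ to the functions of mean zero in $W(\T)$, with the following properties.
\begin{description}
\item[a)] Let $g(n,t)\in\cA_{\ge0}(W(\mathbb Z_P\times\T))$ be small, and put $\mu=\mathcal T(\langle g\rangle)$, the mean being taken over $n$. Then, as $N\to\infty$, the difference between
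\[
\cD\big((g(n,t_n))_n,0\big)\qquad\text{and}\qquad\cD\big(g(\cdot,t),\mu(t)\big)_n\big|_{t=t_n}
\]
tends to zero in $\cA(W_N)$, uniformly on compact sets of $g$.
\item[b)] There are real constants $C_\pm$ such that, at a function $2\lambda x+O(\lambda^2)$ independent of $t$, the derivative of $\mathcal T$ acts on the mode $e^{ilt}$, $l\ne0$, by
\[
\delta\mu=(2\sgn l+C_{\sgn l}\lambda)\,\delta g^{(0)}+O\big(|\lambda|^2|\delta g^{(0)}|+\|\delta g_{\ge1}\|\big).
\]
\end{description}
\end{proposition}

\section{Periodic models: the case of two bands}\label{s4}

Let $\eps>0$. A {\em position} is $p=(c_1,c_2,\vartheta_1,\vartheta_2)$ with $c_j\in\C$, $D:=c_1-c_2\ne0$ and $\vartheta_j\in\mathbb R/4\pi\mathbb Z$. With $j'=3-j$, put
\[
w_j=\frac{\eps e^{-i\vartheta_j/2}}D,\qquad\lambda_j=\frac{w_j}{c_j-c_{j'}},\qquad
U_j=\{|Z-c_j|\le\rho|w_j|\}.
\]
We always assume that $|\lambda_j|=\eps/|D|^2$ is small. The {\em chart} of $p$ in $U_j$ is $X_j=(Z-c_j)/w_j$.

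A band in the variable $x=X_j$ is also a recurrence in $Z$, with coefficients $(c_j+w_jb,\,w_j^2\alpha)$. This replaces $m^\pm$ by $w_j^{\pm1}m^\pm$ and leaves the multiplier unchanged. From now on $m^\pm$ and $\Psi$ refer to the recurrence in $Z$, so they do not depend on the chart.

Consider a pair of $N$-periodic bands, one in each disk. The function
\[
\Lambda_n(Z)=\prod_{j=1}^2(Z-c_j)^2\exp(\ell_{j,n})_{<0}(X_j)
\]
is holomorphic and zero-free outside the disks, and $\Lambda_n\sim Z^4$ at infinity. On $\partial U_j$ the multiplier of the $j$th band equals $\eps^{-2}\Lambda_ne^{\Xi_{j,n}}$, where
\begin{equation}\label{Xi}
\Xi_j=i\vartheta_j+(\ell_j)_{\ge0}-2\log(1+\lambda_jX_j)-(\ell_{j'})_{<0}(X_{j'})
\end{equation}
is holomorphic in $U_j$. This factorization is unique, so $\Lambda$ and $e^{\Xi}$ do not depend on the charts either.

The last two terms in (\ref{Xi}) are $O(\lambda_j)$, and so is their Lipschitz constant. Hence, for each prescribed small $\Xi_j-i\vartheta_j\in\cA_{\ge0}(W_N)$, the system
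\begin{equation}\label{couple}
g_j=\Xi_j-i\vartheta_j+2\log(1+\lambda_jx)+\cD(g_{j'},0)(X_{j'}),\qquad j=1,2,
\end{equation}
is a contraction, uniformly in $N$. For $N=1$ and $\Xi_j=i\vartheta_j$ we call the resulting pair of bands the {\em base} at $p$. It is defined for the radius $2\rho$, and has $g_j=2\lambda_jx+O(\lambda_j^2)$. If $\langle\Xi_j\rangle=i\vartheta_j$, then by (\ref{mean}) the flow of Proposition \ref{bvp} takes the solution of (\ref{couple}) to the base at $p$.

Assume that $\langle\Xi_j\rangle=i\vartheta_j$. A {\em twist} is a sequence $\tau_{j,n}$, holomorphic in $U_j$, with $\nabla\tau_j=\Xi_j$. It is determined by $\tau_{j,0}$, and $\tau^\circ_{j,n}=\tau_{j,n}-in\vartheta_j$ is periodic. The {\em states} of the twisted pair are the pairs of matrix functions
\[
G_j=\Psi_{j,n}\diag\big(e^{\tau^\circ_{j,n}+i\Theta_j},1\big)\quad\text{on }\partial U_j,\qquad n\in\mathbb Z,\ \Theta_j\in\mathbb R .
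\]
They form a compact set. The {\em successor} of the state $(n,\Theta)$ is $(n+1,\Theta+\vartheta)$.

For a state $G$ and an integer $k$, we look for a matrix $Y^{(k)}$, holomorphic and invertible outside the disks, such that $Y^{(k)}G_j^{-1}$ extends to a holomorphic invertible matrix in $U_j$, and
\[
Y^{(k)}=(I+O(1/Z))\diag(Z^k,Z^{-k}).
\]
We use the standard facts on factorization in the Wiener algebra \cite{CG}. The solution is unique, solvability is an open condition on $G$, the solution is continuous in $G$, and for $k=0$ it exists when $G$ is close to $I$.

Call $G$ {\em regular} if $Y^{(k)}$ exists for $-1\le k\le2$. By Liouville's theorem,
\[
Y^{(k+1)}(Y^{(k)})^{-1}=\begin{pmatrix}Z-B_k&e_k\\-1/e_k&0\end{pmatrix},\qquad e_k\ne0 .
\]
So the first rows $y_k$ of the $Y^{(k)}$ satisfy (\ref{rec}) with $A_k=e_k/e_{k-1}$. A regular state thus determines $A_0,B_0,A_1,B_1$ and the matrix $\mathbf Y$ with the rows $y_0,y_{-1}$. This matrix is invertible outside the disks, infinity included. Its columns span two lines $[1:M_-]$ and $[M_+:1]$, and we call $(M_-,M_+)$ the {\em Weyl pair of the state}.

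Three operations on a state affect neither regularity nor the Weyl pair. They are: left multiplication of $G_j$ by a matrix holomorphic and invertible in $U_j$; multiplication of $G_j$ by a scalar exponential; and right multiplication of both $G_j$ by $\diag(e^f,1)$, where $f$ is holomorphic outside the disks and vanishes at infinity. By (\ref{equiv}), {\em the flow therefore preserves the Weyl pairs of all states}, provided the twist is changed to
\begin{equation}\label{newtw}
\tau_j+\Big(\int_0^s\kappa_j\,ds'\Big)_{\ge0}-\Big(\int_0^s\kappa_{j'}\,ds'\Big)_{<0}(X_{j'}).
\end{equation}
Since $\dot\ell=\nabla\kappa$, this is again a twist.

\begin{lemma}\label{succ}
Let $G'$ be the successor of $G$. Then $Y^{(k+2)}$ exists for $G$ if and only if $Y^{(k)}$ exists for $G'$. If both states are regular, the two steps of $(\ref{rec})$ determined by $G$ take $\mathbf Y$ to a scalar multiple of $\mathbf Y'\diag(1,\eps^2/\Lambda_n)$. Moreover, $|\eps^2/\Lambda_n|\le1/2$ outside the disks.
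\end{lemma}
\begin{proof}
By (\ref{step}), $G_j$ equals $G_j'\diag(\eps^{-2}\Lambda_n,1)\,m^+_{j,n}$ up to a holomorphic invertible left factor. The function $m^+_{j,n}$ has winding number $-1$. So there is a scalar function $S\sim Z^{-2}$, holomorphic and zero-free outside the disks, such that $m^+_{j,n}/S$ is holomorphic and zero-free in $U_j$. Then
\[
Y^{(k+2)}=S\diag(\eps^2,1)\,Y'^{(k)}\diag(\eps^{-2}\Lambda_n,1),
\]
which gives the first two assertions. On $\partial U_j$ we have $\eps^{-2}\Lambda_n=X_j^2e^{\ell_j-\Xi_j}$, which has modulus at least $2$. The maximum principle gives the last assertion.
\end{proof}

\begin{definition}
A {\em model} at $p$ is a twisted pair of periodic bands, defined for the radius $2\rho$, with the following properties. The functions $\phi_j$ are those of the base at $p$. Under the flow with $h=ix$, the trajectory of each band is small in $\cB_N$ and converges to the base. The {\em simple model} at $p$ is the base itself, with $\tau_{1,0}=\log\eps$ and $\tau_{2,0}=0$.
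\end{definition}

\begin{lemma}\label{simple}
Let $p$ range over a compact set, and let $\eps$ be sufficiently small. Then all states of the simple model are regular. If one of the disks lies in $|Z|>r$, both functions of each Weyl pair are branched beyond $r$.
\end{lemma}
\begin{proof}
First we solve the problem with $k=0$ for data $C_j(X_j)\diag(1,e_j)$, where $C_j-I$ is small and $|e_1/e_2|\asymp\eps^{\pm1}$. A constant diagonal right factor common to both disks does not affect solvability, so we may assume that $|e_j|\asymp\eps^{\pm1/2}$. Factor $C_j=H_j\hat C_j$, with $H_j$ holomorphic and invertible inside the disk, and $\hat C_j=I+O(1/X_j)$ holomorphic and invertible outside. We may replace the data by $\diag(1,e_j)^{-1}\hat C_j\diag(1,e_j)$. These matrices extend to the circles $|Z-c_j|=|D|/3$, where they are $I+O(\eps^{1/2})$. So the problem is solvable.

Up to a left factor, our states have this form, with $e_j=w_je^{-\tau_j}$ and $|e_1/e_2|=1/\eps$. For $k=1$ we must solve the problem with $k=0$ for the data $G_j\diag((Z-c_1)^{-1},Z-c_1)$. By (\ref{step}) we may also multiply $G_1$ on the right by $\diag(1/m^-_1,m^+_1)$. The new data have the same form, with $e_1$ multiplied by $w_1^2$ and $e_2$ by $D^2$. Now $|e_1/e_2|\asymp\eps$. Lemma \ref{succ} then gives solvability for every $k$.

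On $\partial U_j$ the two lines of a state are the images of $[1:m_j^-]$ and $[m_j^+:1]$ under a matrix holomorphic and invertible in $U_j$. For a constant band, (\ref{ric}) consists of quadratic equations. Their discriminant $(x-b)^2-4\alpha(x)$ has two simple zeros in the disk. A single-valued continuation of $M_-$ or $M_+$ would give a single-valued square root of it near these zeros, which is impossible.
\end{proof}

Next we describe the admissible motions of the bands. Let $\theta_1(t),\theta_2(t)$ be small real trigonometric polynomials of mean zero. Solve by contraction, in $\cA_{\ge0}(W(\T))$, the system
\begin{equation}\label{cyc}
g_j=i\theta_j+2\log(1+\lambda_jx)+\cD(g_{j'},\mu_{j'})(X_{j'}),\qquad\mu_j=\mathcal T(g_j),
\end{equation}
where $\cD$ is applied for each $t$ with $N=1$. The {\em cycle} of $p$ generated by $\theta$ is the loop $p(t)$ given by
\[
c_j(t)=c_j-\tfrac12w_j\mu_j(t),\qquad\vartheta_j(t)=\vartheta_j+\theta_j(t).
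\]
Read in the charts of $p$, the base at $p(t)$ has $\ell_j^{(-1)}=\mu_j(t)$ and $\Xi_j=i\vartheta_j(t)$. By uniqueness, it is the pair with the coordinates $(g_j(t),\mu_j(t))$. The cycle is smooth in $p$, $\eps$ and the coefficients of $\theta$. It is therefore smooth in $t$ too, because (\ref{cyc}) commutes with translations. Note that {\em the mean of $c_j(t)$ is exactly $c_j$}.

In the inductive step there is a parameter $\nu\ge1$, and $\eps=\eps(\nu)$ is smooth. We suppose that certain regular states are called {\em good}. Goodness is to depend only on $\nu$ and the Weyl pair, and to be stable under small changes of $\nu$ and of the state. A model is good if all its states are. A {\em family} of models depends smoothly on $(\nu,p)$ and has a common period over each bounded range of $\nu$.

\begin{proposition}\label{insert}
Let a family of good models be given on an open set $\mathcal O$ of pairs $(\nu,p)$. Let $\mathcal C$ be a set of such pairs which is compact over each compact range of $\nu$. Let $\theta$ be small, of degree at most $2$, smooth in $(\nu,p)$, and zero for $\nu$ outside a compact interval $I$. If the cycle of every point of $\mathcal C$ lies in $\mathcal O$, then there is a family of good models on a neighborhood of $\mathcal C$. It agrees with the given one where $\operatorname{dist}(\nu,I)\ge1$.
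\end{proposition}
\begin{proof}
We work on compact neighborhoods of the relevant parts of $\mathcal C$ and of its cycles. Let $P$ be a common period there.

{\em Step 1: preparation.} Apply the flow $h=ix$ to the given models for a long time, changing the twist by (\ref{newtw}). The Weyl pairs do not change. By Proposition \ref{bvp}, the trajectories are smooth functions of the parameters with values in $\cB_P$. Hence the bands become as close to their bases as we wish, together with two derivatives in the parameters. Next replace $\tau_{j,0}$ by a Taylor polynomial of high degree. The models stay good. Multiply the time of the flow and the change of $\tau_{j,0}$ by a cutoff in $\nu$, equal to $1$ near $I$ and to $0$ where $\operatorname{dist}(\nu,I)\ge1$.

For $\nu$ near $I$, the bands and twists are now holomorphic for $|X_j|<2\rho$. The matrices $\Psi$ are holomorphic and invertible for $\rho/2<|X_j|<2\rho$. Consequently the model at a point $p(t)$ of a cycle can be read in the charts of $p$, and its states can be taken on the circles of $p$.

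{\em Step 2: joining the models along a cycle.} Let $g_j(n,t)$ be the part $\ell_{\ge0}$ of the model at $p(t)$, in the charts of $p$. Its mean over $n$ is the solution of (\ref{cyc}). By Step 1, the rest is as small as we wish in $W(\mathbb Z_P\times\T)$. The speed $iX_j$ for $p$ is, up to an additive constant, the speed for $p(t)$ times a number close to $1$. So Lemma \ref{tilt} and the uniqueness in Proposition \ref{bvp} show that the part $\ell_{<0}$ of this model is $\cD(g_j(\cdot,t),\mu_j(t))$.

Let $\tau^\circ_j(n,t)$ be the periodic part of its twist. For a large multiple $N$ of $P$, prescribe
\begin{equation}\label{presc}
\Xi_{j,n}=i\vartheta_j(t_n)+\tau^\circ_j(n+1,t_{n+1})-\tau_j^\circ(n,t_n).
\end{equation}
Then $\langle\Xi_j\rangle=i\vartheta_j$. Although $\tau^\circ$ may be very large, it is smooth in $t$ and does not depend on $N$. Therefore (\ref{presc}) differs by $o(1)$, in $\cA(W_N)$, from the function $\Xi_{j,n}$ of the model at $p(t_n)$. In particular $\Xi_j-i\vartheta_j$ is small, and we can solve (\ref{couple}).

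By Proposition \ref{two}a and (\ref{Xi}), the sequences $g_j(n,t_n)$ satisfy (\ref{couple}) with an error $o(1)$. Since (\ref{couple}) is a uniform contraction, the exact solution differs from them by $o(1)$. By Proposition \ref{two}a and Lemma \ref{coord}, the new matrices $\Psi_{j,n}$ differ by $o(1)$ from those of the model at $p(t_n)$, uniformly in $n$. Take $\tau_j^\circ(0,0)$ as the initial twist. By (\ref{presc}), the new twist at time $n$ is $\tau_j^\circ(n,t_n)$ plus an imaginary constant. Thus every new state is within $o(1)$ of a state of a prepared model. All this is uniform in the parameters. By compactness we can fix $N$ so large that all new states are good.

{\em Step 3: return to a model at $p$.} Apply the flow of Proposition \ref{bvp} to the new pair for a long time, using (\ref{newtw}) again. The states stay good. The functions $\phi_j$ become those of the base at $p$, the speed becomes $ix$, and $u$ becomes as close to the base as we wish. Lemma \ref{coord} for the radius $2\rho$ shows that the result is a model at $p$. It depends smoothly on $(\nu,p)$.

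Where $\theta=0$, Step 2 returns the prepared model itself, by uniqueness. So we may cut off the time of the last flow in $\nu$, outside $I$, and join the new family to the prepared one.
\end{proof}

\section{Non Hermitian Jacobi matrices with permanent spurious eigenvalues}\label{s5}

For $\nu\ge1$ put $d_\nu=1/(18\nu^4)$ and
\[
K_\nu=\{p:\ 1/(4\nu)\le|D|\le8\nu,\ |c_1|\le100\nu^5\}.
\]
For $d_\nu\le d\le1$ define
\[
\cE_{\nu,d}(p)=\frac{|D|^2}{9\nu^2d}+\frac{d^2|c_1|^2}{9\nu^2}+\varkappa\,\eps\Ree\lambda_2 .
\]
The next lemma gives cycles along which $\cE$ is larger {\em at every phase} than at the center.

\begin{lemma}\label{walk}
Let $\varkappa=\varkappa(\nu)>0$, and then $\eps=\eps(\nu)>0$, be sufficiently small smooth functions. There are $v,v'\in\C^2$, smooth in $(\nu,d,p)$ for $p\in K_\nu$, such that the cycle generated by $\theta=\Ree(ave^{it}+a^2v'e^{2it})$ satisfies
\[
\cE_{\nu,d}(p(t))\ge\cE_{\nu,d}(p)+c\,a^2\qquad(t\in\T,\ 0\le a\le a_0).
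\]
The constants $c,a_0>0$ are uniform for bounded $\nu$.
\end{lemma}
\begin{proof}
The constants in the $O$-terms depend only on a bound for $\nu$. Linearize (\ref{cyc}) at $\theta=0$. We have $\cD=\mu/x+O(x^{-2})$, and $1/X_{j'}=-\lambda_{j'}+O(\eps^2)$ on $U_j$. Hence
\[
\delta g_j=i\theta_j-\lambda_{j'}\delta\mu_{j'}+O(\eps^2).
\]
Let $\tilde\theta$ be the conjugate function, so that the multiplier $\sgn l$ takes $\theta$ to $i\tilde\theta$. Proposition \ref{two}b gives $\delta\mu_j=-2\tilde\theta_j+O(\eps)$, and then
\begin{equation}\label{lin}
\delta c_j=w_j\big(\tilde\theta_j+C'\lambda_j\tilde\theta_j+iC''\lambda_j\theta_j+2i\lambda_{j'}\theta_{j'}+O(\eps^2)\big)
\end{equation}
with real constants $C',C''$.

For $\theta=\Ree(ve^{ilt})$, $l=1,2$, translation invariance shows that the first variation of $\cE$ is $\Ree(\mathcal L_l(v)e^{ilt})$, with a complex linear functional $\mathcal L_l$. We claim that $\mathcal L_l\ne0$.

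Write the differential of the quadratic part of $\cE$ as $\Ree(\Gamma_1\delta c_1+\Gamma_2\delta c_2)$. Then $\Gamma_2w_2=2|D|^2\lambda_2/(9\nu^2d)$ is a positive multiple of $\lambda_2$. By (\ref{lin}), the coefficient of $\tilde\theta_j$ in the first variation is $\Ree(\Gamma_jw_j)+O(\eps^2)$. The coefficient of $\theta_2$ is
\[
\Ree\big(i\lambda_2(C''\Gamma_2w_2+2\Gamma_1w_1)\big)+\tfrac12\varkappa\eps\Imm\lambda_2+O(\eps^3).
\]
If $\mathcal L_l=0$, all these coefficients vanish. Then $\Gamma_1w_1$, $\Gamma_2w_2$ and $\lambda_2$, which are $O(\eps)$, are purely imaginary up to $O(\eps^2)$. So the first term in the last display is $O(\eps^3)$, while the second has modulus $\varkappa\eps^2/(2|D|^2)+O(\eps^3)$. This is a contradiction for small $\eps$.

Write $\mathcal L_1(v)=L_1v_1+L_2v_2$, and take $v=(L_2,-L_1)/|(L_1,L_2)|$. By translation invariance again,
\[
\cE(p(t))-\cE(p)=a^2H+a^2\Ree\big((Q+\mathcal L_2(v'))e^{2it}\big)+O(a^3),
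\]
where $H$ and $Q$ do not depend on $v'$. (This last $O$-term may depend on $\eps$.) Let $v'$ be the solution of $\mathcal L_2(v')=-Q$ of least norm.

It remains to see that $H>0$. The means of $c_j(t)-c_j$ and of $\theta_j(t)$ are zero. So $H$ is the mean of half the Hessian of $\cE$, evaluated on the first variation of the cycle. The quadratic part of $\cE$ is positive definite in $(c_1,c_2)$, and by (\ref{lin}) it contributes at least $c'\eps^2$, with $c'>0$ independent of $\varkappa$ and $\eps$. The last term of $\cE$ contributes $O(\varkappa\eps^2)$. Hence $H>0$ for small $\varkappa$.
\end{proof}

We fix $\varkappa(\nu)$ and $\eps(\nu)$ so that Lemmas \ref{simple} and \ref{walk} hold on $K_\nu$. We also require that $\rho|w_j|\le1/(4\nu)$ there, and that the last term of $\cE$ is at most $1/10$ in modulus.

If $p\in K_\nu$ and $\cE_{\nu,1}(p)\ge1$, then $\max|c_j|\ge\nu$. For an integer $i\ge1$, consider the Weyl pairs of the simple models at such $p$, with $i\le\nu\le i+1$. They form a compact set, and by Lemma \ref{simple} they are branched beyond $i/2$. Choose an increasing sequence $r_i$ such that these pairs are holomorphic, of modulus less than $1/2$, on $|Z|\ge r_i$, and such that all disks with $\nu\le i+2$, $p\in K_\nu$, lie in $|Z|<r_i/2$. Let $\mathcal U_i$ be the union of the open balls around these pairs given by Theorem \ref{montel}, with $r=i/2$ and $r'=r_i$. We call a regular state {\em good} if its Weyl pair belongs to $\mathcal U_i$ whenever $i\le\nu\le i+1$. This notion has the properties required in Proposition \ref{insert}.

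\begin{proposition}\label{root}
There is a family of good models at the positions $p_\nu=(0,-1/\nu,0,0)$, $\nu\ge1$.
\end{proposition}
\begin{proof}
For a smooth function $d=d(\nu)\in[d_\nu,1]$ put
\[
\mathcal C(d)=\{(\nu,p):\ p\in K_\nu,\ \cE_{\nu,d(\nu)}(p)\ge1\}.
\]
The simple models form a family of good models near $\mathcal C(1)$. Suppose that we have such a family near $\mathcal C(d)$. Let $d'\le d$ agree with $d$ outside a compact interval $I$. We show that there is also one near $\mathcal C(d')$, provided $d-d'$ is less than a positive constant depending only on $I$.

Let $(\nu,p)\in\mathcal C(d')\setminus\mathcal C(d)$. At some $d''\in[d',d]$ we have $\cE_{\nu,d''}(p)=1$ and $\partial_d\cE_{\nu,d''}(p)\le0$. The inequality says that the first term of $\cE$ is at least twice the second. So the first term lies between $0.6$ and $1.1$, and
\begin{equation}\label{inner}
1/(2\nu)\le|D|\le4\nu,\qquad|c_1|\le50\nu^5 .
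\end{equation}
Take a smooth cutoff $\chi(\nu,p)$ which equals $1$ on the set (\ref{inner}) for $\nu\in I$. Let it be supported in the interior of $K_\nu$ and in $\operatorname{dist}(\nu,I)\le1$. Use the cycles of Lemma \ref{walk} for $\cE_{\nu,d(\nu)}$, with $a=a_1\chi$. Here $a_1>0$ is so small that the cycles stay in $K_\nu$ and Proposition \ref{insert} is applicable.

Cycles of points of $\mathcal C(d)$ stay in $\mathcal C(d)$, since $\cE$ does not decrease. At the other points of $\mathcal C(d')$ we have $\chi=1$ and $\cE_{\nu,d}\ge1-O(d-d')$, and the cycle gains at least $ca_1^2$. So it lies in $\mathcal C(d)$ if $d-d'$ is small enough. Proposition \ref{insert} now gives a family near $\mathcal C(d')$, unchanged where $\operatorname{dist}(\nu,I)\ge2$.

In finitely many such steps we lower $d$ to $d_\nu$ on $[i,i+1]$, changing it only on $[i-1,i+2]$. We do this for $i=1,2,\dots$ in turn. Each bounded range of $\nu$ is affected only finitely many times. In the end we have a family near $\mathcal C(d_\nu)$. This set contains $(\nu,p_\nu)$, because the first term of $\cE_{\nu,d_\nu}(p_\nu)$ equals $2$.
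\end{proof}

\begin{theorem}\label{main}
There is a function $f$, meromorphic in $\C$ and analytic at $0$, such that for every large $n$ its diagonal Pad\'e approximant $[n/n]$ has a pole $\zeta_n$, and $\zeta_n\to0$. In particular, no subsequence of $\{[n/n]\}$ converges uniformly in any neighborhood of $0$, even in the spherical metric.
\end{theorem}
\begin{proof}
We run through the models of Proposition \ref{root} with a slowly increasing parameter $1=\nu_0\le\nu_1\le\cdots\to\infty$. Let $G[0]$ be any state at $p_1$. To obtain $G[n+1]$, take the successor of $G[n]$ and change $\nu_n$ to $\nu_{n+1}$, keeping the time index and the phases $\Theta$. Let $A_{2n},B_{2n},A_{2n+1},B_{2n+1}$ be the coefficients determined by $G[n]$. They define a Jacobi matrix.

The disks at $p_\nu$ lie in $|Z|\le2/\nu$. Use the columns of $\mathbf Y[n]$ as a basis at the index $2n$. By Lemma \ref{succ}, for $3/\nu_n\le|Z|\le\infty$ the double step of (\ref{rec}) acts on lines as
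\[
(I+O(\epsilon_n))\diag(1,\eps^2/\Lambda),\qquad|\eps^2/\Lambda|\le1/2 .
\]
Here $\epsilon_n\to0$ as $\nu_{n+1}-\nu_n\to0$, uniformly for bounded $\nu_n$. Consider the cones of lines with slope at most $\delta$ about the first and the second basis vector. If $\epsilon_n\ll\delta\ll1$, the step maps the first cone into the one of slope $3\delta/4$. Its inverse does the same for the second cone, and contracts slopes there by a factor at most $3/4$.

We choose $\nu_n$ together with nonincreasing slopes $\delta_n\ge\frac34\delta_{n-1}$. We alternately lower $\delta$ while $\nu$ is kept fixed, and cross a unit interval of $\nu$ in small steps while $\delta$ is kept fixed. In this way we arrange that $\epsilon_n\ll\delta_n$, and that any two holomorphic lines in the two cones at the index $2n$, over $|Z|\ge r_i$, form a pair in $\mathcal U_i$ for $i=\lfloor\nu_n\rfloor$. This is possible because the states are good and form compact sets over bounded ranges of $\nu$.

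The backward images of the second cones shrink to a line $[M_+^{(2n)}:1]$ at each index $2n$. It is holomorphic for $3/\nu_n<|Z|\le\infty$, lies in the second cone, and $M_+^{(2n)}(\infty)=0$. The relations
\[
M_+^{(k)}=A_k/(Z-B_k-M_+^{(k+1)})
\]
show that $F=M_+^{(0)}/A_0$ is the Weyl function of our matrix, and that $M_+^{(k)}=R_k/R_{k-1}$. They also continue $F$ meromorphically to $|Z|>3/\nu_n$ for every $n$. Hence $F$ is meromorphic in $\C\setminus\{0\}$ and holomorphic at infinity.

The initial line $[Q_0:Q_{-1}]=[1:0]$ differs from the second line of $G[0]$ throughout $r_1\le|Z|\le\infty$. If we keep $\nu=1$ long enough at the start, $[Q_{2n}:Q_{2n-1}]$ enters the first cone over this region, and then stays in it. Thus for every large $n$ the Weyl pair of $F$ at the index $2n$ belongs to $\mathcal U_i$, $i=\lfloor\nu_n\rfloor$.

Fix $T\in[1,2]$. By Theorem \ref{montel}, the approximants of $\varphi_T$ of orders $6n,\dots,6n+5$ each have a pole in $|z|^3>\lfloor\nu_n\rfloor/2$. The function $\varphi_T$ is meromorphic off the origin and holomorphic at infinity. So $f(\zeta)=\varphi_T(1/\zeta)$ has the stated poles $\zeta_n$. Finally, $[n/n](\zeta_n)=\infty$ and $f(\zeta_n)\to f(0)=0$, which excludes uniform convergence near $0$.
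\end{proof}

\begin{corollary}\label{jac}
There is a complex Jacobi matrix whose Weyl function is holomorphic at infinity and meromorphic in $\C\setminus\{0\}$, and for which the spectral radius of $J_n$ tends to infinity along the whole sequence.
\end{corollary}
\begin{proof}
The moments of $\varphi_T$ are the derivatives of the entire function
\[
\mathfrak m(T)=\frac1{2\pi i}\oint e^{Tz}F(z^3)\,dz .
\]
So its $n$th Hankel determinant is the Wronskian of $\mathfrak m,\dots,\mathfrak m^{(n-1)}$. If this vanished identically, $F(z^3)$ times a nonzero polynomial would be a polynomial. That is impossible, because the continued fraction of $F$ does not terminate. For all but countably many $T$, therefore, no Hankel determinant vanishes. For such $T\in[1,2]$, a constant multiple of $\varphi_T$ is the Weyl function of a Jacobi matrix. The eigenvalues of its blocks are the poles of the approximants.
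\end{proof}

\section{Concluding remarks and further questions}\label{s6}

The function of Theorem \ref{main} is single-valued and has no singularities in the plane other than poles. So the failure of the conjecture does not depend on natural boundaries or branch points of $f$, as it does in \cite{L03,Bu}. By the Nuttall--Pommerenke theorem its approximants converge in capacity throughout the plane, and still no subsequence converges uniformly near the point of expansion. After a dilation, $f$ is holomorphic in any prescribed disk.

Two questions remain. The periods in Proposition \ref{insert} come from compactness, so we obtain no bound on the growth of $f$. Also, we have no control over the poles of $f$ that arise while $\nu$ increases. Removing them would change the continued fraction on the very scales on which the construction works. We therefore do not know whether $f$ can be taken entire.

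\section{Appendix. The two-scale limit}

We prove Proposition \ref{two}. Put $\delta=2\pi/N$, and let $C_0$ be the space of continuous functions on $[0,\infty)$ which vanish at infinity. Let $\cB^\sharp$ consist of the pairs $f=(f^s,f^q)$ of a slow and a quick part,
\[
f^s(t,\sigma)=\sum_lf_l^s(\sigma)e^{ilt},\qquad
f^q(n,t,s)=\sum_{\xi,l}f^q_{\xi,l}(s)e^{i\xi n+ilt},
\]
where $\xi$ runs over the frequencies of period $P$. All coefficients lie in $C_0$, except that $f^s_0\in C_0+\C$. The norm is the sum of the sup norms of all coefficients. With the product
\[
fg=\big(f^sg^s,\ f^s|_{\sigma=0}\,g^q+f^q\,g^s|_{\sigma=0}+f^qg^q\big)
\]
and the shift in $n$, this is an algebra of the kind considered in Section \ref{s3}. Define linear maps $\iota_N:\cB^\sharp\to\cB_N$, of norm at most one, by
\[
(\iota_Nf)_n(s)=f^s(t_n,\delta s)+f^q(n,t_n,s).
\]
As $N\to\infty$, they commute with products and with the shift up to errors that tend to zero in norm. For single modes this follows from $\delta l\to0$ and from
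\[
\sup_s|f_l^s(\delta s)-f_l^s(0)|\,|g^q_{\xi,l'}(s)|\to0 .
\]
The general case follows by dominated convergence.

Next we define on $\cB^\sharp$ the linear operators occurring in (\ref{prof}) and (\ref{fix}). We regard $\langle g\rangle$ as slow data and $g-\langle g\rangle$ as quick data.
\begin{itemize}
\item On a quick mode $(\xi,l)$ with $\xi\ne0$, use the operators of the frequency $\xi$.
\item On a quick mode with $\xi=0$, put $\mathcal K=0$.
\item On a slow mode $l\ne0$, use the same formulas in the variable $\sigma$, with $\omega$, $e^{i\xi}-1$ and $E(\xi)$ replaced by $|l|$, $il$ and $\left(\begin{smallmatrix}0&-l/2\\-2l&0\end{smallmatrix}\right)$.
\item Treat the slow mode $l=0$ as the zero mode, with $\mu=0$.
\end{itemize}
These operators obey the same bounds as before, and they too commute asymptotically with $\iota_N$. In the first case this is continuity in the frequency $\xi+l\delta$. In the second it holds because the kernel $\omega e^{-\omega|s-s'|}$, applied to a fixed function in $C_0$, gives a result that tends uniformly to zero as $\omega\to0$. In the third it follows on substituting $\sigma=\delta s$. Dominated convergence again extends this from single modes to all elements.

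All nonlinear maps of Section \ref{s3} are built from these operations by power series and contractions with uniform constants. Hence (\ref{fix}) has a unique small solution $u^\sharp$ in $\cB^\sharp$. The solution in $\cB_N$ with the data $g(n,t_n)$ and $\mu=0$ differs from $\iota_Nu^\sharp$ by $o(1)$, and the same holds for $\ell$. As the bounds are uniform, the convergence is uniform on compact sets of data.

The map $f\mapsto f^s$ is a homomorphism. So the slow part of $u^\sharp$ solves the closed problem
\begin{equation}\label{slow}
\partial_\sigma u=\partial_t\cF(u,\phi,h),
\end{equation}
with the trivial shift in $\cF$ and with the data $\langle g\rangle$. We define $\mathcal T(\langle g\rangle)$ as its second component at $\sigma=0$. This map is analytic, commutes with translations, and takes values of mean zero.

For fixed $t$, the map $f\mapsto f^s(t,0)+f^q(\cdot,t,\cdot)$ is a homomorphism into $\cB_P$ which commutes with the shift. Since $\psi(0)=1$ and $\psi'(0)=0$, it takes $\phi$ and $h$ to the functions (\ref{prof}) for the data $g(\cdot,t)$. It takes $u^\sharp$ to a small solution of (\ref{fix}) for these data, whose second component has the constant mean $\mu(t)$. By uniqueness this is the solution of Proposition \ref{bvp}. Evaluation at $s=0$ proves a).

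For b), linearize (\ref{slow}) at the given constant. As $\cF$ is linear in $h$, the mode $l$ satisfies
\[
\partial_\sigma\hat u=-l\,\partial_u\cF(u,\phi,x)\,\hat u+O(|l|\,\|\delta g_{\ge1}\|).
\]
The function $\cF(\cdot,\cdot,x)$ has real Taylor coefficients. So its derivative here is $\left(\begin{smallmatrix}0&1/2\\2&0\end{smallmatrix}\right)$, plus $\lambda$ times a real matrix, plus $O(\lambda^2)$. Up to $O(\|\delta g_{\ge1}\|)$, a bounded solution starts on the decaying eigenvector. This eigenvector is $(1,\ 2\sgn l+C_{\sgn l}\lambda+O(\lambda^2))$, with real $C_\pm$. This proves b). \hfill$\square$

\end{document}
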